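\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\spt}{spt}

\begin{document}
\title[The anisotropic De Giorgi conjecture]{On the anisotropic De Giorgi conjecture up to dimension eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove De Giorgi's conjecture for the anisotropic Allen--Cahn equation in $\R^n$, $n\le8$, with no assumption on the limits of the solution, whenever the restriction of the anisotropy to the horizontal hyperplane is $C^2$-close to a Euclidean norm. The anisotropy is otherwise arbitrary, and the range of dimensions is optimal. The main step is the classification of stable solutions for nearly Euclidean anisotropies up to dimension seven, without any energy bound. We also prove the conjecture under the limiting assumption, in every dimension, as soon as the restricted perimeter has only flat minimizers. This contains the theorem of Chen, Lan and Liu in $\R^4$.
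\end{abstract}
\maketitle

\section{Introduction and Main Results}

We study the one-dimensional symmetry of solutions of the anisotropic Allen--Cahn equation
\begin{equation}\label{eq:main}
\dv\bigl(F(Du)DF(Du)\bigr)=u^3-u\quad\text{in }\R^n,
\end{equation}
where $F$ is a smooth, uniformly convex norm. For $F(p)=|p|$ this is the equation $\Delta u=u^3-u$, about which De Giorgi \cite{DG} asked the following.

\smallskip
\noindent\textbf{Conjecture.} Let $u\in C^2(\R^n)$ be a solution with
\begin{equation}\label{eq:mono}
|u|\le1,\qquad \partial_{x_n}u>0 .
\end{equation}
If $n\le8$, then the level sets of $u$ are hyperplanes.
\smallskip

Ghoussoub--Gui \cite{GG} settled the case $n=2$, and Ambrosio--Cabr\'e \cite{AC} the case $n=3$. Savin \cite{Savin} reached $n\le 8$ under the limiting assumption
\begin{equation}\label{eq:limit}
\lim_{x_n\to\pm\infty}u(y,x_n)=\pm1\quad\text{for every }y\in\R^{n-1};
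\end{equation}
see also Wang \cite{Wang}. Del Pino--Kowalczyk--Wei \cite{dPKW} disproved the statement for $n\ge9$. Assumption \eqref{eq:limit} was removed only recently, through the classification of stable solutions in $\R^{n-1}$. This was done for $n=4$ in \cite{LLW1,CFFFS}, and for $n\le8$ by OpenAI \cite{OAI}; see also \cite{GJL}.

In the anisotropic case the answer depends on $F$. Simon \cite{Simon} proved the Bernstein theorem for graphs in $\R^4$ for every $F$, and for graphs in $\R^n$, $n\le8$, when $F$ is $C^3$-close to the Euclidean norm. Chen--Lan \cite{CL} lowered this to $C^2$-closeness, while Mooney--Yang \cite{MY} found a nonflat entire graph in $\R^5$. For \eqref{eq:main} itself, Lu--Wang--Wei--Wu \cite{LWWW} gave anisotropies with nonplanar stable solutions for $n\ge4$ and nonplanar monotone solutions for $n\ge5$. The work closest to ours is that of Chen--Lan--Liu \cite{CLL}, who proved the conjecture for every $F$ when $n=4$ and \eqref{eq:limit} holds.

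Throughout, an \emph{anisotropy} is an even, positively one-homogeneous function $F\in C^{4,\alpha}(\R^n\setminus\{0\})$, positive away from $0$, such that $\Phi=\frac12F^2$ satisfies
\[
\lambda I\le D^2\Phi(p)\le\Lambda I\qquad(p\ne0)
\]
with $0<\lambda\le\Lambda$. We call $F$ \emph{$\delta$-Euclidean} if $(1-\delta)G\le D^2\Phi\le(1+\delta)G$ for some constant positive definite matrix $G$. We write
\[
\bar F(p')=F(p',0),\qquad p'\in\R^{n-1}.
\]
A \emph{planar front} is a solution $g(p\cdot x+c)$, where $F(p)=1$ and $g(t)=\tanh(t/\sqrt2)$.

Our main result requires neither \eqref{eq:limit} nor an energy bound.

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta_*>0$ with the following property. Let $2\le n\le8$, and let $F$ be an anisotropy on $\R^n$ such that $\bar F$ is $\delta_*$-Euclidean. Then every solution $u\in C^2(\R^n)$ of \eqref{eq:main} satisfying \eqref{eq:mono} is a planar front.
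\end{theorem}

The norm $F$ itself need not be close to a Euclidean one. For example, the theorem applies to every anisotropy that is rotationally symmetric about the $p_n$-axis, whatever its ellipticity constants. The bound $n\le8$ is optimal by \cite{dPKW}, and by \cite{LWWW} the hypothesis on $\bar F$ cannot be dropped when $n\ge5$.

Theorem \ref{thm:main} follows from two results. The first holds in all dimensions, under the condition
\begin{equation}\tag{B}\label{eq:B}
\begin{gathered}
\text{every nontrivial global minimizer of the}\\
\text{$\bar F$-perimeter in $\R^{n-1}$ is a halfspace.}
\end{gathered}
\end{equation}

\begin{theorem}\label{thm:B}
Let $n\ge2$, assume \eqref{eq:B}, and let $u\in C^2(\R^n)$ satisfy \eqref{eq:main} and \eqref{eq:mono}. Suppose that each of the limits $u^\pm=\lim_{x_n\to\pm\infty}u$ is one of the constants $\pm1$ or a planar front. Then $u$ is a planar front.
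\end{theorem}

Condition \eqref{eq:B} is automatic for $n\le4$ (Lemma \ref{lem:B}). Hence Theorem \ref{thm:B} contains \cite[Theorem 1.1]{CLL}.

The second result concerns \emph{stable} solutions. These are the weak solutions for which
\begin{equation}\label{eq:stable}
\int_{\{Du\ne0\}}D^2\Phi(Du)D\varphi\cdot D\varphi+\int_{\{Du=0\}}F(D\varphi)^2+\int(3u^2-1)\varphi^2\ge0
\end{equation}
for all Lipschitz $\varphi$ with compact support. The left side is the second variation of the energy.

\begin{theorem}\label{thm:stable}
There is an absolute constant $\delta_*>0$ such that, if $n\le7$ and $F$ is $\delta_*$-Euclidean, then every stable solution $u:\R^n\to[-1,1]$ of \eqref{eq:main} is one of the constants $\pm1$ or a planar front.
\end{theorem}

Here too the dimension is optimal \cite{PW}. Theorems \ref{thm:main} and \ref{thm:stable}, but not Theorem \ref{thm:B}, use the following two recent isotropic results.
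\begin{itemize}
\item[(I)] For $n\le7$, every stable solution $u:\R^n\to[-1,1]$ of $\Delta u=u^3-u$ is $\pm1$ or a planar front (\cite{OAI}; see also \cite[Corollary 1.1]{GJL}).
\item[(II)] For $n\le7$, every complete, connected, two-sided stable minimal hypersurface immersed in $\R^n$ is a hyperplane (Hong--Li--Wang \cite[Theorem 1.1 and Corollary 1.2]{HLW}; the cases $n=4,5,6$ are due to \cite{ChL,CLMS,Mazet}, and $n\le3$ is classical).
\end{itemize}
The constant $\delta_*$ comes from compactness and is not explicit. We do not decide whether the hypothesis on $u^\pm$ in Theorem \ref{thm:B} can be removed for every $F$ satisfying \eqref{eq:B}.

Let us outline the proofs. For Theorem \ref{thm:B} we follow the blow-down scheme of \cite{Savin,CLL}. We classify minimizing subgraphs using only \eqref{eq:B}, and we prove an excess decay by direct energy comparison. The Liouville argument that concludes \cite{CLL} is confined to low dimensions, so we finish by the sliding method of \cite{BHM,Farina}.

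For Theorem \ref{thm:stable}, compactness and (I) only show that $u$ is almost planar on balls of bounded size. At large scales there may be infinitely many curved, interacting layers, and no monotonicity formula is available. We localize the stability inequality to a single layer. This shows that each layer solves the anisotropic minimal surface equation up to an error of critical size. A blow-up argument and (II) then make all layers entire graphs. Stability forces two such graphs to drift apart at a definite logarithmic rate, whereas testing with the horizontal dilation bounds this rate by $C\sqrt\delta$. So there is only one layer.

Several ingredients have isotropic antecedents. The interaction of stable layers was analyzed through the Toda system by Wang--Wei \cite{WW} and in \cite{LLW2}, where spherical averages and radial test functions exclude multiple layers. We avoid that reduction by adapting the test function of Cabr\'e--Figalli--Ros-Oton--Serra \cite{CFRS}. Lemma \ref{lem:z} combines the Sternberg--Zumbrun inequality \cite{SZ} with the test function $1-u^2$ used in \cite{LLW1,GJL}. Our excess is the relative entropy of \cite{FLS}. The analogue of Theorem \ref{thm:stable} for hypersurfaces is proved in \cite{Open}.

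Section \ref{sec:pre} collects the basic estimates and the sliding lemma. Sections \ref{sec:sub} and \ref{sec:flat} treat minimizers. Sections \ref{sec:level}--\ref{sec:number} treat stable solutions. The three theorems are proved in Section \ref{sec:proof}.

\section{Preliminary Estimates}\label{sec:pre}

Put $m=n-1$ and write $x=(y,t)\in\R^m\times\R$, $p=(p_T,p_n)$ and $Du=(D_Tu,u_t)$. Balls in $\R^n$ and $\R^m$ are denoted by $B_r$ and $B'_r$, and $Q_r=B'_r\times(-r,r)$. For a matrix $M$ we write $M[\xi]=M\xi\cdot\xi$. Let
\begin{gather*}
A=D\Phi,\qquad W(s)=\tfrac14(1-s^2)^2,\\
\Psi(s)=\int_0^s\sqrt{2W},\qquad c_W=2\Psi(1)=\int_\R g'^2 .
\end{gather*}
For a function $u$ with $|u|\le1$ we set
\[
\omega=\sqrt{2W(u)}=\frac{1-u^2}{\sqrt2},\qquad e(u)=\Phi(Du)+W(u).
\]
A \emph{solution} is a weak solution of \eqref{eq:main} with $|u|\le1$. It is a \emph{global minimizer} if it minimizes $\int e(u)$ under compactly supported perturbations.

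The difference $v=u_1-u_2$ of two solutions satisfies
\begin{equation}\label{eq:diff}
\dv(MDv)=v\int_0^1W''(u_2+sv)\,ds
\end{equation}
with a measurable symmetric matrix $\lambda I\le M\le\Lambda I$. By Harnack's inequality, ordered solutions that touch coincide. In particular $|u|<1$ unless $u\equiv\pm1$. Difference quotients and the De Giorgi--Nash theorem give uniform local $H^2$ and $C^{1,\beta}$ bounds, and $u$ is $C^3$ where $Du\ne0$. We also use the Modica inequality, valid for every solution (\cite{CFV}, \cite[Theorem 5.1]{DP}):
\begin{equation}\label{eq:modica}
F(Du)\le\omega .
\end{equation}

For $F(p)=1$ define the excess density
\[
X_p(u)=e(u)-\omega\,DF(p)\cdot Du=e(u)-\dv\bigl(\Psi(u)DF(p)\bigr).
\]
Since $X_p(u)=\Phi(Du)-\Phi(\omega p)-A(\omega p)\cdot(Du-\omega p)$, we have
\begin{equation}\label{eq:X}
\tfrac\lambda2|Du-\omega p|^2\le X_p(u)\le\tfrac\Lambda2|Du-\omega p|^2 .
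\end{equation}
The front $g(p\cdot x+c)$ has $X_p\equiv0$, so it is a global minimizer.

\begin{lemma}\label{lem:decay}
Let $v\ge0$ be a bounded continuous weak solution of $\dv(MDv)\ge\frac12v$ in $B_R$, where $\lambda I\le M\le\Lambda I$. Then $v(0)\le Ce^{-cR}\sup v$, with $c,C$ depending only on $n,\lambda,\Lambda$. Consequently every solution satisfies
\begin{equation}\label{eq:decay}
\omega(x)\le C\exp\bigl(-c\dist(x,\{|u|\le\tfrac12\})\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Testing with $v\eta^2$ gives $\int v^2\eta^2\le C\int v^2|D\eta|^2$. Hence $\int_{B_{r-L}}v^2\le\frac12\int_{B_r}v^2$ for a fixed large $L$. We iterate this and use the local boundedness of subsolutions. For \eqref{eq:decay}, note that $v=1-|u|$ solves $\dv(MDv)=|u|(1+|u|)v$ in $\{u\neq0\}$.
\end{proof}

\begin{lemma}\label{lem:slide}
Let $u$ be a solution with $|u|<1$, and let $p\ne0$. Suppose that for every $b<1$ and every unit vector $\xi$ with $\xi\cdot p>0$,
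\begin{equation}\label{eq:cone}
u(x\pm s\xi)\to\pm1\ \text{ as }s\to\infty,\ \text{ uniformly for }x\in\{|u|\le b\}.
\end{equation}
Then $u$ is a planar front.
\end{lemma}

\begin{proof}
Fix $\xi$, and put $u^s=u(\cdot+s\xi)$ and $b=0.9$, so that $W''\ge1$ outside $(-b,b)$. Suppose that at each point where $u>u^s$, the two values lie both in $[-1,-b]$ or both in $[b,1]$. Then \eqref{eq:diff} and Lemma \ref{lem:decay}, applied to $(u-u^s)_+$ with $R\to\infty$, give $u\le u^s$.

This criterion applies for all large $s$. Otherwise $u(x)\ge-b$ and $u(x+s\xi)<b$ for some $x$. The segment $[x,x+s\xi]$ then meets $\{|u|\le b\}$ at a point whose distance from one endpoint is at least $s/2$, contrary to \eqref{eq:cone}.

Let $s_*\ge0$ be the least number such that $u\le u^s$ for all $s\ge s_*$, and suppose $s_*>0$. Then $u^{s_*}-u$ has a positive infimum on $\{|u|\le0.95\}$. If not, a limit $U$ of translates of $u$ by points of this set satisfies $U\le U^{s_*}$ with equality at $0$. So $U$ is periodic in the direction $\xi$, although $U(\pm s\xi)\to\pm1$ by \eqref{eq:cone}. Thus, for $s$ near $s_*$, we have $u^s>u$ on $\{|u|\le0.95\}$ and $u^s\ge u-0.05$ everywhere. The criterion applies again, which contradicts the definition of $s_*$.

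Therefore $\partial_\xi u\ge0$ whenever $\xi\cdot p>0$, so $u$ is a nondecreasing function of $p\cdot x$. Its limits are $\pm1$, and integrating the ordinary differential equation gives the claim.
\end{proof}

\begin{lemma}\label{lem:profiles}
Let $u$ be a solution satisfying \eqref{eq:mono}. Then $u^\pm$ are stable solutions in $\R^{n-1}$ for the anisotropy $\bar F$. If each of them is $\pm1$ or a planar front, then $u$ is a global minimizer.
\end{lemma}

\begin{proof}
The translates $u^T=u(\cdot+Te_n)$ converge to $u^\pm$ in $C^1_{\rm loc}$, so $u^\pm$ are solutions for $\bar F$. The graphs of the translates foliate $\{(x,s):u^-<s<u^+\}$. If $P(x,s)$ is the gradient of the leaf through $(x,s)$, then $(A(P),\Phi(P)-W(s))$ is a divergence-free calibration. Hence each $u^T$ minimizes the energy among its compact perturbations $v$ with $u^-\le v\le u^+$; see \cite{AAC} and the computation in \cite[Lemma 2.2]{CLL}.

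Let $\varphi\ge0$ be Lipschitz with compact support in $\R^m$, and let $s>0$ be so small that $s\varphi<u^+-u^-$. Put $\psi=s\varphi(y)\min\{1,(L+1-|t|)_+\}$. For large $T$, the function $u^T-\psi$ is an admissible competitor for $u^T$. Let $T\to\infty$, divide by $2L$, and let $L\to\infty$. We find that $u^+-s\varphi$ has at least the $\bar F$-energy of $u^+$. Dividing the difference by $s^2/2$ and letting $s\to0$ gives \eqref{eq:stable} for $u^+$ and $\bar F$, by dominated convergence. The left side of \eqref{eq:stable} is unchanged when $\varphi$ is replaced by $|\varphi|$, so $u^+$ is stable. The proof for $u^-$ is symmetric.

If $u^\pm$ are $\pm1$ or planar fronts, they are global minimizers in $\R^n$. Since
\[
e(\min\{v,u^+\})+e(\max\{v,u^+\})=e(v)+e(u^+),
\]
replacing a competitor $v$ for $u$ by $\min\{v,u^+\}$ does not increase its energy. The same holds for truncation from below by $u^-$. So $u$ is a global minimizer.
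\end{proof}

\section{Minimizing Subgraphs}\label{sec:sub}

In this section a \emph{minimizer} is a global minimizer $E\subset\R^n$ of the perimeter $\int_{\partial^*E}F(\nu)$, normalized so that $\partial E$ is the closure of $\partial^*E$. For $x\in\partial E$ put
\[
\beta(E,x,r)=\inf_H r^{-n}|(E\triangle H)\cap B_r(x)|,
\]
where $H$ ranges over the halfspaces with $x\in\partial H$. We recall four standard facts.
\begin{itemize}
\item[(P1)] Both $E$ and its complement occupy a fixed fraction of every ball centered on $\partial E$. Minimizers are compact in $L^1_{\rm loc}$, also along a convergent sequence of anisotropies \cite{DM}.
\item[(P2)] There is $\beta_0(n,\lambda,\Lambda)>0$ such that, if $\beta(E,x,r)\le\beta_0$, then $\partial E\cap B_{cr}(x)$ is a $C^{1,\alpha'}$ graph with scale-invariant bounds \cite{SSA,Figalli}. In particular, $E$ is a halfspace if this holds for arbitrarily large $r$.
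\item[(P3)] The singular set of $\partial E$ is empty for $n\le3$ and $\mathcal H^{n-3}$-null for $n\ge4$ \cite{SSA}.
\item[(P4)] If an $F$-stationary integral varifold is supported in a closed halfspace, then its support contains the boundary hyperplane or is disjoint from it \cite{SW}.
\end{itemize}

\begin{lemma}\label{lem:B}
Condition \eqref{eq:B} holds if $n\le4$. It also holds if $n\le8$ and $\bar F$ is $\delta$-Euclidean with $\delta$ small.
\end{lemma}

\begin{proof}
The case $n=2$ is trivial. If $n\le4$, a blow-down of a nontrivial minimizer in $\R^{n-1}$ is regular at the origin by (P3), so (P2) applies at arbitrarily large scales.

If the second assertion fails, then after linear changes of variables there are $\bar F_k$ with $D^2\bar\Phi_k\to I$ uniformly and corresponding nonflat minimizers $E_k$. By (P2) we may normalize them so that $0\in\partial E_k$ and $\beta(E_k,0,1)\ge\beta_0$. A limit is a nonflat area-minimizing boundary in dimension at most seven, contrary to \cite{Simons}.
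\end{proof}

The next lemma and its proof are taken from \cite[Lemma 4.7]{CLL}, where $n=4$.

\begin{lemma}\label{lem:half}
A nontrivial minimizer that contains a halfspace is a halfspace.
\end{lemma}

\begin{proof}
Assume $0\in\partial E$, and let $E_\infty$ be a blow-down of $E$. It contains a halfspace $H$ with $0\in\partial H\cap\partial E_\infty$. By (P4), $\partial H\subset\partial E_\infty$. By (P3), the two boundaries coincide near almost every point of $\partial H$. Thus $|\partial E_\infty|-|\partial H|$ is a stationary integral varifold whose support does not contain $\partial H$. By (P4) this support misses the origin. Hence $\beta(E_\infty,0,r)=0$ for small $r$, and (P2) applies to $E$ at arbitrarily large scales.
\end{proof}

\begin{proposition}\label{prop:subgraph}
Assume \eqref{eq:B}. If $E$ is a nontrivial minimizer and $E-se_n\subset E$ for all $s>0$, then $E$ is a halfspace.
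\end{proposition}

\begin{proof}
Let $\mathcal N$ be the class of counterexamples, and let $E\in\mathcal N$. As $s\to\infty$, the sets $E\mp se_n$ converge monotonically to minimizing cylinders $G_\pm\times\R$, with
\[
G_+\times\R\subset E\subset G_-\times\R .
\]
Comparison on long cylinders shows that $G_\pm$ minimize the $\bar F$-perimeter. By Lemma \ref{lem:half}, applied to $E$ and to its complement, neither is a halfspace. So $G_+=\varnothing$ and $G_-=\R^m$. By (P1), $\partial E$ contains no vertical line.

On the regular set, the component $\nu_n\ge0$ of the outer normal solves the Jacobi equation. If it vanishes at a point, it vanishes on a connected component $\Gamma$ of the regular set. Then $\Gamma$ is locally a vertical cylinder, so its projection to $\R^m$ has positive $\mathcal H^{n-2}$ measure. By (P3), some vertical line meets $\Gamma$ and misses the singular set. Its intersection with $\Gamma$ is open and closed in the line, so the line lies in $\partial E$, which is impossible. Hence $\nu_n>0$ at all regular points of all members of $\mathcal N$.

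Suppose that $\nu_n(x_k)\to0$ at regular points $x_k\in\partial E$. By (P2) and continuity there are $r_k$ with $\beta(E,x_k,r_k)=\beta_0$. A limit of $(E-x_k)/r_k$ satisfies $\beta(\cdot,0,1)=\beta_0$, so it belongs to $\mathcal N$. By (P2) it is regular at the origin, with $\nu_n(0)=0$. This is a contradiction.

Thus $\inf\nu_n>0$, and $E$ is the subgraph of an entire Lipschitz function. Its derivatives are bounded entire solutions of a uniformly elliptic equation in divergence form, hence constant. So $\mathcal N$ is empty.
\end{proof}

\section{Improvement of Flatness}\label{sec:flat}

In this section $F$ and $n\ge2$ are arbitrary, and $u$ is a global minimizer with $|u|<1$. We use the following known facts.
\begin{itemize}
\item[(M1)] For $r\ge1$ we have $\int_{B_r(x)}e(u)\le Cr^m$. If $|u(x)|\le b<1$ and $r\ge r_b$, then each of the sets $\{\pm u>\frac12\}\cap B_r(x)$ has measure at least $c_br^n$ \cite{CC,PV}.
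\item[(M2)] Every sequence $R_k\to\infty$ has a subsequence along which $u(R_k\cdot)\to\mathbf 1_{E^c}-\mathbf 1_E$ in $L^1_{\rm loc}$, where $E$ minimizes the $F$-perimeter. This is the usual consequence of $\Gamma$-convergence \cite{Bou}; see \cite[Proposition 3.1]{CLL}.
\end{itemize}
For $F(p)=1$ define
\[
\cT(x,r,p)=r^{-m}\int_{B_r(x)}X_p(u).
\]

\begin{lemma}\label{lem:height}
Let $|u(x_k)|\le b<1$, $r_k\to\infty$, $p_k\to p$ and $\cT(x_k,r_k,p_k)\to0$. Then $u(x_k+r_kx)\to\sgn(p\cdot x)$ locally uniformly in $B_1\setminus p^\perp$.
\end{lemma}

\begin{proof}
By (M1), the functions $\Psi(u(x_k+r_k\cdot))$ are bounded in $BV(B_1)$, and any limit $U$ takes only the values $\pm c_W/2$. By \eqref{eq:X} and the Cauchy--Schwarz inequality,
\[
r_k^{-m}\int_{B_{r_k}(x_k)}|D\Psi(u)-\omega^2p_k|\to0 .
\]
So $DU$ is a nonnegative measure times $p$, and $U=\frac{c_W}2\sgn(p\cdot x-t_0)$ for some $t_0$. By the density estimate, for every $b'<1$, the rescaled sets $\{|u|\le b'\}$ can accumulate in $B_1$ only on $\{p\cdot x=t_0\}$. This gives $t_0=0$ and the uniform convergence.
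\end{proof}

\begin{lemma}\label{lem:glue}
Let $v$ and $\eta$ be Lipschitz, with $|v|\le1$, $0\le\eta\le1$, $|D\eta|\le2$ and $\spt\eta$ compact. Then
\[
\int_{\{\eta=1\}}X_p(u)\le\int_{\{\eta=1\}}X_p(v)+C\int_{\{0<\eta<1\}}\bigl(e(u)+e(v)+|u-v|^2\bigr).
\]
\end{lemma}

\begin{proof}
Since $X_p-e$ is a null Lagrangian, $u$ minimizes $\int X_p$. Compare $u$ with $(1-\eta)u+\eta v$, and use $0\le X_p\le Ce$ and the Lipschitz continuity of $\sqrt W$.
\end{proof}

\begin{proposition}\label{prop:improve}
Let $b<1$. There are $\theta\in(0,\frac12)$ and $\eps_0,C_1>0$ with the following property. If $|u(x)|\le b$, $F(p)=1$ and
\[
\eps^2:=\cT(x,r,p)+r^{-1/2}\le\eps_0^2,
\]
then there is $p'$ with $F(p')=1$, $|p'-p|\le C_1\eps$ and $\cT(x,\theta r,p')\le\eps^2/4$.
\end{proposition}

\begin{proof}
We find $\theta$ and $C_1$, depending only on $F$, such that every sequence $(x_k,r_k,p_k)$ with $\eps_k\to0$ has a subsequence satisfying the conclusion. We mostly omit the index $k$.

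Translate $x$ to the origin. Change variables by a linear map that sends $e_n$ to $DF(p)$ and $\R^m\times\{0\}$ isometrically onto $p^\perp$. These maps and their inverses are bounded, and the density $X_p$ is invariant. In the new variables,
\[
p=e_n,\qquad F(e_n)=1,\qquad DF(e_n)=e_n,
\]
and we may assume that $D^2_{TT}F(e_n)=D^2_{TT}\Phi(e_n)$ converges to a positive definite matrix $\mathsf B$. Choose $R=cr$ so that $Q_{4R}$ lies in the original ball. Note that $\eps^2R\to\infty$. By Lemma \ref{lem:height} and \eqref{eq:decay}, there is $H=o(R)$ with $H\ge1$ and
\begin{equation}\label{eq:tail}
|u-\sgn t|\le R^{-10}\quad\text{in }Q_{2R}\cap\{|t|\ge H\}.
\end{equation}

\emph{Step 1. The height function.} For $y\in B'_{2R}$ put
\[
d(y)=\int_{-R}^RX_{e_n}(u)\,dt,\qquad h(y)=-\frac1{c_W}\int_{-R}^R\Psi(u)\,dt .
\]
Then $\int_{B'_{2R}}d\le C\eps^2R^m$ and $|h|\le2H$. Moreover $\int\omega^2dt\le2\int e(u)\,dt\le2(c_W+d)$. Since $c_WDh=-\int\omega D_Tu\,dt$, it follows that
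\begin{equation}\label{eq:Dh}
|Dh|\le C(d^{1/2}+d).
\end{equation}
We claim that
\begin{equation}\label{eq:line}
\int_{-R}^R|u-\sgn(t-h)|^2dt\le C(1+Hd).
\end{equation}
Where $d$ exceeds a small constant, this follows from \eqref{eq:tail}. Elsewhere,
\[
\int(\partial_t\Psi(u))_-dt\le\int|u_t-\omega|^2dt\le Cd<\Psi(\tfrac12)-\Psi(-\tfrac12).
\]
Let $t_0$ be the first height at which $u=\frac12$. Then $u<\frac12$ below $t_0$ and $u>-\frac12$ above it. Hence $|u-\sgn(t-t_0)|^2$ and $|\Psi(u)-\Psi(\sgn(t-t_0))|$ are both at most $C\omega^2$. Integration gives $|h-t_0|\le C$ and then \eqref{eq:line}.

The Lipschitz truncation by the maximal function provides $\tilde h$ on $B'_R$ with $|D\tilde h|\le C$, $|\tilde h|\le2H$ and
\[
|\{\tilde h\ne h\}|\le C\int_{B'_{2R}\cap\{|Dh|>1\}}|Dh|\le C\eps^2R^m .
\]
By \eqref{eq:Dh} and \eqref{eq:line},
\begin{gather}
\int_{B'_R}\bigl(|D\tilde h|^2+|Dh-D\tilde h|\bigr)\le C\eps^2R^m,\notag\\
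\int_{Q_R}|u-g(t-\tilde h)|^2\le CR^m(1+H\eps^2)=o(\eps^2R^{m+1}).\label{eq:L2}
\end{gather}
Write $\tilde h(Ry)=c_k+\eps Rv_k(y)$, where $v_k$ has mean zero on $B'_1$. Along a subsequence, $v_k\to v$ weakly in $H^1(B'_1)$ and strongly in $L^2$, with $\|v\|_{H^1}\le C$. We may also assume that, as measures on $B_1'$,
\[
\eps^{-1}Dh(R\cdot)\rightharpoonup Dv,\qquad \eps^{-2}d(R\cdot)\rightharpoonup\mu,\qquad|Dv_k|^2\rightharpoonup\mu'.
\]

\emph{Step 2. A lower bound for $\mu$.} For $\xi\in\R^m$ let $p_\xi=(-\eps\xi,1)/F(-\eps\xi,1)$. Taylor's formula and Euler's identity give
\[
D_TF(p_\xi)=-\eps\mathsf B\xi+o(\eps),\qquad \partial_nF(p_\xi)=1-\tfrac12\eps^2\mathsf B[\xi]+o(\eps^2).
\]
Also $\int_{-R}^R\omega Du\,dt=c_W(-Dh,1+O(R^{-10}))$. Therefore
\begin{equation}\label{eq:tilt}
\eps^{-2}\int_{-R}^RX_{p_\xi}(u)(R\cdot,t)\,dt\rightharpoonup\mu-c_W\mathsf B\xi\cdot Dv+\frac{c_W}2\mathsf B[\xi].
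\end{equation}
The limit is nonnegative for every $\xi$. Using a countable dense set of $\xi$, we obtain $\mu\ge\frac{c_W}2\mathsf B[Dv]$.

\emph{Step 3. An upper bound for $\mu$.} Fix $\frac12<s<s'<s''<1$ with $\mu'(\partial B'_s)=0$. Let $\varphi\in C^\infty(\overline{B'_1})$, and let $\chi\in C_c^\infty(B'_{s'})$ be a cutoff equal to $1$ on $B'_s$. Define
\[
\psi(Ry)=c_k+\eps R\bigl(\chi\varphi+(1-\chi)v_k\bigr)(y).
\]
Then $|\psi|=o(R)$, and $\psi=\tilde h$ outside $B'_{s'R}$. Moreover
\[
\int_\R X_{e_n}\bigl(g(t-\psi)\bigr)dt=c_W\bigl(\Phi(-D\psi,1)-\tfrac12\bigr)\le C|D\psi|^2 .
\]
Apply Lemma \ref{lem:glue} to $g(t-\psi)$, with the transition of $\eta$ in $\{R-1<|t|<R\}$ and in a shell $\{\rho<|y|<\rho+1\}$ between the radii $s'R$ and $s''R$. The first region contributes $o(\eps^2R^m)$, by \eqref{eq:tail} and \eqref{eq:modica}. By (M1), \eqref{eq:L2} and averaging in $\rho$, some shell contributes at most $CR^{m-1}+o(\eps^2R^m)=o(\eps^2R^m)$. In the limit,
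\begin{multline*}
\mu(B'_s)\le\frac{c_W}2\int_{B'_s}\mathsf B[D\varphi]+C\mu'\bigl(\overline{B'_{s''}}\setminus B'_s\bigr)\\
+C\int_{B'_{s''}\setminus B'_s}\bigl(|D\varphi|^2+|D\chi|^2|\varphi-v|^2\bigr).
\end{multline*}
Let $\varphi$ tend in $H^1$ to the function $\hat v$ that equals $v$ outside $B'_s$ and solves $\dv(\mathsf BD\hat v)=0$ in $B'_s$. Then let $s''\to s$. We get $\mu(B'_s)\le\frac{c_W}2\int_{B'_s}\mathsf B[D\hat v]$. Together with Step 2, this gives $v=\hat v$ and $\mu=\frac{c_W}2\mathsf B[Dv]$ in $B'_s$.

Finally take $\xi=Dv(0)$. Interior estimates give $|\xi|\le C$. They also show that the limit in \eqref{eq:tilt}, which is $\frac{c_W}2\mathsf B[Dv-\xi]$, is at most $C|y|^2$ in $B'_{1/4}$. Let $p'$ correspond to $p_\xi$ in the original variables. Then $|p'-p|\le C\eps$ and $\limsup\eps^{-2}\cT(x,\theta r,p')\le C\theta^2$. It remains to choose $\theta$ small.
\end{proof}

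\begin{corollary}\label{cor:savin}
If $u(R_kx)\to\sgn(p\cdot x)$ in $L^1_{\rm loc}$ for some $R_k\to\infty$ and some $p$ with $F(p)=1$, then $u$ is a planar front.
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:glue} with $v=g(p\cdot x)$, and average over the unit shells in $B_{4R_k}\setminus B_{2R_k}$. This gives $\cT(0,2R_k,p)\to0$.

Fix $b<1$ and $x$ with $|u(x)|\le b$. Then $T_k:=\cT(x,R_k,p)\to0$. Put $r_j=\theta^jR_k$ and $p_0=p$. For large $k$, and as long as $r_j\ge r_*:=16\eps_0^{-4}$, Proposition \ref{prop:improve} inductively yields $p_j$ with
\[
\cT(x,r_j,p_j)\le4^{-j}T_k+r_j^{-1/2},\qquad|p_j-p|\le C\bigl(T_k^{1/2}+r_j^{-1/4}\bigr).
\]
By \eqref{eq:X} and (M1), $\cT(x,r,p)\le C(T_k+r^{-1/2})$ for $r_*\le r\le R_k$. Letting $k\to\infty$, we obtain $\cT(x,r,p)\le Cr^{-1/2}$ for all $r\ge r_*$ and all $x\in\{|u|\le b\}$. Lemma \ref{lem:height} now gives \eqref{eq:cone}, and Lemma \ref{lem:slide} applies.
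\end{proof}

\section{Approximation of Level Sets}\label{sec:level}

In Sections \ref{sec:level}--\ref{sec:number} we assume that
\[
2\le n\le7,\qquad (1-\delta)I\le D^2\Phi\le(1+\delta)I,\qquad\delta\le\tfrac14,
\]
and that $u$ is a stable solution with $|u|<1$. Constants $c,C$ depend only on $n$ unless stated otherwise.

Put $a=D^2\Phi(Du)$ where $Du\ne0$, and $a=(1+\delta)I$ elsewhere. Define
\[
\cL=\dv(aD\,\cdot\,)-W''(u),\qquad \cQ(\varphi)=\int a[D\varphi]+W''(u)\varphi^2 .
\]
By \eqref{eq:stable}, $\cQ\ge0$ on compactly supported $H^1$ functions. We have $A(Du)=aDu$. Since $D^2u=0$ almost everywhere on $\{Du=0\}$, we also have $\partial_iA(Du)=aDu_i$, and hence $\cL u_i=0$. Set
\[
w=g^{-1}(u),\qquad q=1-F(Dw)^2,\qquad K=|D^2w|^2+q^2 .
\]
Then $Du=\omega Dw$, and $\omega=g'(w)$ is comparable to $e^{-\sqrt2|w|}$. By \eqref{eq:modica}, $0\le q\le1$ and $|Dw|^2\le\frac43$.

\begin{lemma}\label{lem:local}
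Given $\eps,L>0$, the following holds if $\delta$ is small enough. For every $x$ with $|w(x)|\le L$, there is a unit vector $\nu_x$ such that $|Dw-\nu_x|\le\eps$ in $B_L(x)$.
\end{lemma}

\begin{proof}
Suppose that the assertion fails at the origin along a sequence with $\delta_k\to0$. A subsequence converges in $C^1_{\rm loc}$ to a solution of the isotropic equation with $|u(0)|<1$. The limit is stable, because $a_k\to I$ uniformly. By (I) it is a planar front, which is a contradiction.
\end{proof}

For small $\delta$, it follows that $\Sigma=\{u=0\}$ is a nonempty closed $C^3$ hypersurface with normal $\nu=Du/|Du|$. Every point of $\{|u|\le\frac12\}$ lies within distance $2$ of $\Sigma$. By \eqref{eq:decay},
\begin{equation}\label{eq:decay2}
\omega\le Ce^{-c\dist(\cdot,\Sigma)},\qquad|w|\ge c\dist(\cdot,\Sigma)-C .
\end{equation}

\begin{lemma}\label{lem:z}
The function $z=(|Du|^2+\omega^2)^{1/2}$ satisfies $\omega\le z<2\omega$, $\cL z\in L^1_{\rm loc}$ and $\cL z\ge c\,\omega K$.
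\end{lemma}

\begin{proof}
The equation and the identity $a[Du]=F(Du)^2$ give
\[
\cL\omega=\sqrt2\,\omega^2q,\qquad\operatorname{tr}(aD^2w)=-\sqrt2\,uq .
\]
Let $Z=(Du,\omega)/z=(Dw,1)/\sqrt{1+|Dw|^2}$. Test the equations for $u_1,\dots,u_n,\omega$ with $\varphi Z_1,\dots,\varphi Z_{n+1}$ and add. Since $Dw$ is bounded, we obtain
\[
\cL z=z\sum_ja[DZ_j]+\frac\omega z\cL\omega\ge c\,\omega|D^2w|^2+c\,\omega^2q .
\]
Finally $q^2=u^2q^2+(1-u^2)q^2\le C|D^2w|^2+\sqrt2\,\omega q$.
\end{proof}

We localize stability with the following identity. Let $\psi\in H^1_{\rm loc}$ be continuous with $\cL\psi\in L^1_{\rm loc}$, let $S$ be open and bounded, and let $\eta$ be Lipschitz. If $\eta\psi_+$ vanishes near $\partial S$, then testing $\cL\psi$ with $\eta^2\psi_+\mathbf 1_S$ gives
\begin{equation}\label{eq:loc}
\cQ(\eta\psi_+\mathbf 1_S)=\int_S\psi_+^2\,a[D\eta]-\int_S\eta^2\psi_+\cL\psi .
\end{equation}

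For the rest of this section we assume that
\begin{equation}\label{eq:config}
0\in\Sigma,\qquad|\nu_T|\le\tau_0\ \text{ on }\Sigma\cap B_{20R},\qquad R\ge R_0,\qquad\delta\le\delta_0 .
\end{equation}
The small constant $\tau_0$ is chosen first, then $R_0$ and $\delta_0$. All three depend only on $n$.

Through each point of $\Sigma\cap Q_{5R}$ passes a graph over $B'_{5R}$, of slope at most $2\tau_0$, that is contained in $\Sigma$. We call these graphs \emph{sheets}. They are disjoint, and $u_t$ has opposite signs on consecutive sheets.

Let $f$ be the sheet through $0$. Replacing $u$ by $-u$ if necessary, we assume $u_t>0$ on it. Let $f_+$ be the next sheet above $f$, provided there is one with $f_+(0)\le2R$. Otherwise put $f_+\equiv R$ and call it \emph{artificial}. Define $f_-$ symmetrically, and put
\begin{gather*}
S=\{(y,t):|y|<2R,\ f_-(y)<t<f_+(y)\},\\
\zeta=\min\{1,(c_1R-|w|)_+\}.
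\end{gather*}
Note that $|D\zeta|\le C$, and that $\omega\le Ce^{-c_1R}$ where $\zeta<1$.

\begin{lemma}\label{lem:S}
We have $\int_{f_-}^{f_+}\omega\,dt\le C$ for $|y|<2R$. If $c_1$ is small, then $\zeta$ vanishes near the artificial parts of $\partial S$, and $|D_Tw|\le\frac1{10}$ on $S\cap\{\zeta>0\}$.
\end{lemma}

\begin{proof}
In $S$, the distance to $\Sigma$ is at least $c\min\{|t-f|,|t-f_+|,|t-f_-|\}$. On an artificial part of $\partial S$ it is at least $R/2$. So the first two assertions follow from \eqref{eq:decay2}.

Let $v=1-|u|$ and $U=\{v<\frac1{12}\}$. In $U$ we have $W''(u)\ge1$ and
\[
\cL v=(1+2|u|)v^2\le3v^2,\qquad\cL(v^2)\ge(1+2|u|-u^2)v^2\ge v^2 .
\]
Hence $\bar v=v-3v^2$ satisfies $\cL\bar v\le0$ and $\omega/2\le\bar v\le\omega$ in $U$. By Lemma \ref{lem:local} and \eqref{eq:config}, $|D_Tw|\le2\tau_0$ in $B_{15R}\setminus U$. Therefore, for $i\le m$, the functions $(\pm u_i-5\tau_0\bar v)_+\mathbf 1_U$ are bounded subsolutions in $B_{15R}$ to which Lemma \ref{lem:decay} applies. We conclude that
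\[
|D_Tw|\le C\tau_0+Ce^{-cR+\sqrt2|w|}\quad\text{in }S,
\]
which proves the last assertion.
\end{proof}

The function
\[
V(y)=\int_{f_-(y)}^{f_+(y)}\zeta^2\omega^2K\,\mathbf 1_{\{w_t\ge0\}}\,dt
\]
controls both the curvature of the sheet $f$ and its interaction with its neighbors.

\begin{proposition}\label{prop:sheet}
For every $\eta\in H^1_0(B'_{2R})$,
\begin{equation}\label{eq:hardy}
\int V\eta^2\le C\int|D\eta|^2 .
\end{equation}
For every ball $B'_r(y_0)\subset B'_R$ and every $\varphi\in H^1_0(B'_r(y_0))$,
\begin{equation}\label{eq:mse}
\Bigl|\int D_TF(-Df,1)\cdot D\varphi\Bigr|\le Cr^{(m-2)/2}\|D\varphi\|_{L^2}.
\end{equation}
\end{proposition}

\begin{proof}
We may take $\eta$ and $\varphi$ smooth with compact support. The function $\psi=u_t+z/4$ is negative near the adjacent sheets, where $w_t\le-\frac12$. It is at least $\omega/4$ where $w_t\ge0$, and $\cL\psi\ge c\,\omega K$ by Lemma \ref{lem:z}. Apply \eqref{eq:loc} with the cutoff $\eta(y)\zeta$. Stability and Lemma \ref{lem:S} give
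\[
\int V\eta^2\le C\int_S\omega^2|D(\eta\zeta)|^2\le C\int|D\eta|^2+Ce^{-cR}\int\eta^2 .
\]
Poincar\'e's inequality yields \eqref{eq:hardy}. In particular $\int_{B'_r(y_0)}V\le Cr^{m-2}$.

The vector field $J=e(u)e_n-u_tA(Du)$ is divergence free, and $|J|\le C\omega^2$. Let $\chi=\chi_0(w_t)\zeta^2$, where $\chi_0$ is smooth, $\chi_0=0$ on $(-\infty,0]$ and $\chi_0=1$ on $[\frac12,\infty)$. Then $\chi$ vanishes near the top and bottom of $S$. Testing $\dv J=0$ with $\varphi\chi\mathbf 1_S$ gives
\begin{equation}\label{eq:flux}
\int G\cdot D\varphi=\int_S\varphi\,J\cdot D\chi,\qquad G:=\int_{f_-}^{f_+}\chi A_T(Dw)\,\omega^2w_t\,dt .
\end{equation}
Where $0\le w_t\le\frac12$ and $\zeta>0$, Lemma \ref{lem:S} gives $q\ge\frac12$, and hence $|D^2w|\le K$. By \eqref{eq:hardy} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:force}
\Bigl|\int_S\varphi\,J\cdot D\chi\Bigr|\le C\int(V+e^{-cR})|\varphi|\le Cr^{(m-2)/2}\|D\varphi\|_{L^2}.
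\end{equation}

It remains to identify $G$. Let $\Theta$ be the odd function with $\Theta(s)=\int_s^\infty g'^2$ for $s>0$. Then $|\Theta(w)|\le C\omega^2$. On a vertical segment of $S$, the function $\Theta(w)$ jumps by $c_W$ at $t=f(y)$ and has derivative $-\omega^2w_t$ elsewhere. So, for every absolutely continuous $N(t)$ vanishing at the endpoints,
\begin{equation}\label{eq:parts}
\int N\omega^2w_t\,dt=c_WN(f(y))+\int\Theta(w)N'\,dt .
\end{equation}
Take $N=\chi A_T(Dw)$, and put $p_0=Dw(y,f(y))$. For almost every $y$,
\[
|G-c_WA_T(p_0)|\le CV^{1/2}+Ce^{-cR}.
\]
Now $A(p_0)=F(p_0)DF(-Df,1)$ and $|1-F(p_0)|\le q(y,f(y))$. On $\{|t-f(y)|\le1\}$ we have $\zeta=1$, $w_t>0$, $\omega\ge c$ and $q^2+q_t^2\le CK$. Thus $q(y,f(y))\le CV^{1/2}$, and
\[
|G-c_WD_TF(-Df,1)|\le CV^{1/2}+Ce^{-cR}.
\]
Together with \eqref{eq:flux} and \eqref{eq:force}, this proves \eqref{eq:mse}.
\end{proof}

\begin{corollary}\label{cor:camp}
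Let $\xi_{y,r}$ be the mean of $Df$ over $B'_r(y)$. For $y\in B'_{R/2}$ and $0<r\le s\le R/2$,
\begin{equation}\label{eq:camp}
\Bigl(\fint_{B'_r(y)}|Df-\xi_{y,s}|^2\Bigr)^{1/2}\le C\Bigl(\frac sR\Bigr)^{1/2}+\frac Cr .
\end{equation}
\end{corollary}

\begin{proof}
On $\{|\xi|\le2\tau_0\}$, the derivative of $\xi\mapsto-D_TF(-\xi,1)$ differs from $I$ by at most $\kappa=C(\tau_0+\delta_0)$. Let $I(r)$ be the left side of \eqref{eq:camp} for $s=r$, and let $\hat f$ be the harmonic replacement of $f$ in $B'_r(y)$. Taking $\varphi=f-\hat f$ in \eqref{eq:mse}, we get
\[
\Bigl(\fint_{B'_r(y)}|Df-D\hat f|^2\Bigr)^{1/2}\le\kappa I(r)+\frac Cr .
\]
Hence $I(\theta r)\le C(\theta+\kappa\theta^{-m/2})I(r)+C\theta^{-m/2}/r$ for $\theta<\frac12$. Choose $\theta$, and then $\kappa$, so small that the coefficient of $I(r)$ is at most $\theta^{1/2}$. Iteration gives $I(r)\le C(r/R)^{1/2}+C/r$. Summing over the dyadic radii between $r$ and $s$ proves \eqref{eq:camp}.
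\end{proof}

\section{Limits of Stable Solutions}\label{sec:limit}

\begin{proposition}\label{prop:parallel}
Let $\tau>0$ be small. If $\delta$ is small enough, depending on $\tau$, then after a rotation $|\nu_T|\le C\tau$ on all of $\Sigma$.
\end{proposition}

\begin{proof}
\emph{Step 1. The regularity scale.} Consider the following property of a number $\rho>0$:
\begin{equation}\label{eq:rho}
|\nu(x)-\nu(x')|\le\tau\quad\text{whenever }\dist_\Sigma(x,x')<\rho,
\end{equation}
where $\dist_\Sigma$ is the intrinsic distance. If it holds, then around each $x\in\Sigma$ the hypersurface contains a graph of slope at most $2\tau$ over the disc of radius $\rho/2$ in $T_x\Sigma$. Two such graphs, with centers at distance at most $\tau\rho$, would cross if their base planes made an angle larger than $C\tau$. Since $\Sigma$ is embedded,
\begin{equation}\label{eq:near}
|\nu_T|\le C\tau\quad\text{on }\Sigma\cap B_{\tau\rho}(x)
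\end{equation}
in coordinates for which $\nu(x)=e_n$. So it suffices to prove \eqref{eq:rho} for every $\rho$.

Suppose that this fails along a sequence with $\delta_k\to0$. Let $\rho=\rho_k$ be the largest number satisfying \eqref{eq:rho}. By Lemma \ref{lem:local}, $\rho\to\infty$. After a translation, $0\in\Sigma_k$, and $\nu$ oscillates by more than $\tau$ on the intrinsic ball of radius $2\rho$ about $0$. By \eqref{eq:near}, assumption \eqref{eq:config} holds at every point of $\Sigma_k$ with $R=\tau\rho/20$.

\emph{Step 2. The limit hypersurface.} Fix $L\ge1$. By Lemma \ref{lem:local}, the gradient of a sheet oscillates by $o(1)$ on discs of radius $L$. Apply \eqref{eq:camp} at $y$ and $y'$, at the scales between $L$ and $2(L+|y-y'|)$. We obtain
\[
|Df(y)-Df(y')|\le C\Bigl(\frac{|y-y'|}R\Bigr)^{1/2}+\frac CL+o(1)\qquad(y,y'\in B'_{R/10}).
\]
Since $L$ is arbitrary, the sheets of $\Sigma_k/\rho$ subconverge in $C^1$ on discs of a fixed radius. By \eqref{eq:mse}, the limits are weak solutions of the Euclidean minimal surface equation, so they are smooth.

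The usual gluing of graphical charts, as in \cite{Langer}, gives a pointed limit of $(\Sigma_k/\rho,0)$. It is a complete, connected, two-sided minimal immersion $\iota:M\to\R^n$. Every compact subset of $M$ embeds into $\Sigma_k/\rho$ by maps converging to $\iota$ in $C^1$. The normal of $M$ is not constant. By (II), we reach a contradiction once we show that $M$ is stable.

\emph{Step 3. Stability.} Let $\varphi\in C_c^\infty(M)$; in this step constants may depend on $\varphi$. Cover $\spt\varphi$ by finitely many intrinsic balls $M_i$ of radius $\tau/100$. Write $\varphi^2=\sum_i\varphi_i^2$ with $\varphi_i\in C_c^\infty(M_i)$. Extend $\varphi_i$ to $\eta_i\in C_c^\infty(\R^n)$, supported in a thin tubular neighborhood of $\iota(M_i)$ and constant along the normals near $\iota(M_i)$.

Let $S_i$ and $\zeta_i$ be the objects of Section \ref{sec:level} at the point of $\Sigma_k$ that corresponds to the center of $M_i$. Choose an orthonormal basis $\xi_{i1},\dots,\xi_{in}$ whose members all have scalar product $n^{-1/2}$ with the normal at that point. Then each $\partial_{\xi_{ij}}u$ is positive near the central sheet of $S_i$ and negative near the adjacent sheets. Define a vector-valued function $Y$ by
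\[
Y_{ij}=\eta_i(x/\rho)\,\zeta_i\,(\partial_{\xi_{ij}}u)_+\mathbf 1_{S_i}.
\]
For vector-valued functions, let $a[D\,\cdot\,]$ denote the sum over the components. Then
\begin{equation}\label{eq:kato}
0\le\cQ(|Y|)=\sum_{i,j}\cQ(Y_{ij})-\int_{\{Y\ne0\}}|Y|^2\,a\bigl[D(Y/|Y|)\bigr].
\end{equation}

Fix $L$. By Lemma \ref{lem:local}, for large $k$ the set $S_i\cap\{|w|<L\}$ consists of a neighborhood $N_i$ of the central sheet and of pieces along the adjacent sheets. On those pieces $Y_{ij}=0$. Put $N=\bigcup_iN_i$ and $\tilde\eta_i=\eta_i(x/\rho)\mathbf 1_{N_i}$. On $N$ we have $Y_{ij}=\tilde\eta_i\partial_{\xi_{ij}}u$. Since $\cL\partial_\xi u=0$, identity \eqref{eq:loc} and Lemma \ref{lem:S} give
\[
\sum_{i,j}\cQ(Y_{ij})\le\int_N|Du|^2a[D\tilde\eta]+\bigl(Ce^{-L}+o(1)\bigr)\rho^{m-2}.
\]
On $N$, the function $Y$ equals $\tilde\eta\otimes Du$ up to a constant orthogonal map. So the last integrand in \eqref{eq:kato} is there equal to
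\[
|Du|^2\bigl(a[D\tilde\eta]-a[D|\tilde\eta|]+|\tilde\eta|^2a[D\nu]\bigr).
\]
It is nonnegative elsewhere. Hence
\begin{equation}\label{eq:approxstab}
\int_N|Du|^2|\tilde\eta|^2a[D\nu]\le\int_N|Du|^2a[D|\tilde\eta|]+\bigl(Ce^{-L}+o(1)\bigr)\rho^{m-2}.
\end{equation}

We pass to the limit by the coarea formula for $w$. On $N$ we have $|Du|=(1+o(1))g'(w)$ and $a\to I$. By Lemma \ref{lem:local}, for $|s|<L$ the rescaled level set $\{w=s\}\cap N$ converges in $C^1$, as a single copy, to a neighborhood of $\spt\varphi$ in $M$. Along this convergence, $\tilde\eta_i\to\varphi_i$ and $\rho D\tilde\eta_i\to\nabla_M\varphi_i$ uniformly. Thus $\rho\,|D|\tilde\eta||\to|\nabla_M\varphi|$ boundedly and almost everywhere.

Moreover $|D\nu|$ dominates the second fundamental form $\mathrm{II}$ of the level sets, whose weighted $L^2$ norm is lower semicontinuous under $C^1$ convergence of graphs. Divide \eqref{eq:approxstab} by $\rho^{m-2}$ and use Fatou's lemma. We get
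\[
\int_{-L}^Lg'^2\,ds\ \int_M\bigl(|\mathrm{II}|^2\varphi^2-|\nabla_M\varphi|^2\bigr)\le Ce^{-L}.
\]
Letting $L\to\infty$ shows that $M$ is stable.
\end{proof}

\section{The Number of Layers}\label{sec:number}

Fix $\tau$ much smaller than $\tau_0$, and let $\delta$ be small. By Proposition \ref{prop:parallel}, $\Sigma$ is a locally finite union of disjoint entire graphs, and \eqref{eq:config} holds at each of its points for all large $R$. Let $R\to\infty$ and then $s\to\infty$ in \eqref{eq:camp}. For each sheet $f$ we find $\xi\in\R^m$ such that
\begin{equation}\label{eq:slope}
\fint_{B'_r(y)}|Df-\xi|^2\le\frac C{r^2}\qquad(y\in\R^m,\ r>0).
\end{equation}
Poincar\'e's inequality on dyadic balls and the Lipschitz bound then give
\begin{equation}\label{eq:log}
|f(y)-f(y')-\xi\cdot(y-y')|\le C\log(2+|y-y'|).
\end{equation}
The sheets are disjoint, so they all have the same $\xi$.

Rotate so that their common asymptotic direction is horizontal. Then change variables by the linear map that fixes $\R^m\times\{0\}$ and sends $e_n$ to $DF(e_n)$. This map is $I+O(\delta)$. So the preceding results hold in the new variables with $C\delta$ in place of $\delta$, and we keep the name $\delta$. Now \eqref{eq:slope} and \eqref{eq:log} hold with $\xi=0$. Since $F$ is even, $A_T(0,p_n)=0$ for all $p_n$, and hence
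\begin{equation}\label{eq:AT}
|A_T(p)-p_T|\le\delta|p_T| .
\end{equation}

\begin{lemma}\label{lem:gap}
The gap $\gamma=f_+-f$ between two consecutive sheets satisfies
\begin{equation}\label{eq:gap}
\fint_{B'_r}\gamma\ge c\log r-C\qquad(r\ge1).
\end{equation}
There are at most $C$ sheets, and only one if $m\le2$. Moreover,
\begin{equation}\label{eq:tiltbound}
\int_{B'_r\times\R}|D_Tu|^2\le Cr^{m-2}\qquad(r\ge1).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:local}, $\gamma\ge1$. We may assume $u_t>0$ on $f$. Above $f(y)$, the derivative $w_t$ passes from a value at least $\frac12$ to its first zero within distance $\gamma(y)$. On that interval $\omega\ge ce^{-C\gamma}$ and $\int w_{tt}^2\,dt\ge1/(4\gamma)$. Letting $R\to\infty$ in \eqref{eq:hardy}, we obtain
\[
\int e^{-C\gamma}\eta^2\le C\int|D\eta|^2\qquad\text{for all }\eta\in C_c^\infty(\R^m).
\]
For $m\le2$, logarithmic cutoffs show that this is impossible, so there is only one sheet. In general it gives $\fint_{B'_r}e^{-C\gamma}\le Cr^{-2}$, and Jensen's inequality yields \eqref{eq:gap}.

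If $f_1<\dots<f_k$ are consecutive sheets, then \eqref{eq:gap} and \eqref{eq:log} give
\[
(k-1)(c\log r-C)\le f_k(0)-f_1(0)+C\log(2+r).
\]
Letting $r\to\infty$, we find $k\le C$.

By \eqref{eq:decay2}, $\omega$ now decays exponentially in $t$, and $\int_\R\omega^2dt\le C$. Apply \eqref{eq:loc} to $\psi=z$ with a product cutoff, and remove the vertical cutoff. Lemma \ref{lem:z} gives
\begin{equation}\label{eq:Kbound}
\int_{B'_r\times\R}\omega^2K\le Cr^{m-2}.
\end{equation}
Lemma \ref{lem:S} with $R\to\infty$ gives $|D_Tw|\le\frac1{10}$ everywhere, so $w_t^2+q\ge\frac12$. Use \eqref{eq:parts} on a whole vertical line, with $N=w_t|D_Tw|^2$ and one signed jump term for each sheet $f_j$. We get
\begin{align*}
\int_\R\omega^2|D_Tw|^2dt&\le2\int_\R\omega^2(w_t^2+q)|D_Tw|^2dt\\
&\le C\sum_j|Df_j|^2+C\int_\R\omega^2|D_Tw|K^{1/2}dt .
\end{align*}
Young's inequality, \eqref{eq:slope} and \eqref{eq:Kbound} now prove \eqref{eq:tiltbound}.
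\end{proof}

\begin{proposition}\label{prop:one}
If $\delta$ is small, then $\Sigma$ consists of a single sheet.
\end{proposition}

\begin{proof}
We may assume $3\le m\le6$. Put $r=|y|$ and $h=y\cdot D_Tu=ru_r$. Regard $y$, $D_Tu$ and $A_T=A_T(Du)$ as horizontal vectors in $\R^n$. From $\cL u_i=0$ and $aDu_i=\partial_iA(Du)$ we obtain
\begin{gather*}
\cL h=\dv(aD_Tu+A_T),\\
(aD_Tu+A_T)\cdot Du_i=\partial_i(A_T\cdot D_Tu).
\end{gather*}
Let $\eta(y)$ be Lipschitz with compact support. By the exponential decay in $t$ and \eqref{eq:Kbound}, $h\eta\in H^1(\R^n)$. Test the first identity with $h\eta^2$, insert the second, and integrate by parts in $y$. The result is
\begin{multline}\label{eq:dil}
0\le\cQ(h\eta)=\int h^2a[D\eta]+\eta^2\bigl(a[D_Tu]+(1-m)A_T\cdot D_Tu\bigr)\\
+\int h\,(aD_Tu+A_T)\cdot D(\eta^2)-(A_T\cdot D_Tu)\,y\cdot D(\eta^2).
\end{multline}

For $R\ge2$ take $\eta=\min\{1,r^{1-m/2}\}\min\{1,(2-r/R)_+\}$. By \eqref{eq:tiltbound}, the regions $\{r<1\}$ and $\{r>R\}$ contribute at most $C$. In $\{1<r<R\}$ we use $|a-I|\le\delta$ and \eqref{eq:AT}. The total integrand in \eqref{eq:dil} is there
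\[
-\frac{(m-2)(10-m)}4\,r^{2-m}u_r^2+O\bigl(\delta\,r^{2-m}|D_Tu|^2\bigr).
\]
Summing \eqref{eq:tiltbound} over dyadic annuli, we conclude that
\begin{equation}\label{eq:radial}
\int_{\{1<r<R\}\times\R}r^{2-m}u_r^2\le C+C\delta\log R .
\end{equation}

Suppose that there are two consecutive sheets $f_1<f_2$. For $|s|\le1$, Lemma \ref{lem:local} shows that near $f_j$ the level set $\{w=s\}$ is a graph $f_j^s$, with $|f_j^s-f_j|\le2$ and $\partial_rf_j^s=-w_r/w_t$. Put
\[
\Gamma=\frac12\int_{-1}^1(f_2^s-f_1^s)\,ds .
\]
Then $|\Gamma-(f_2-f_1)|\le4$ and $|\partial_r\Gamma|^2\le C\int_\R u_r^2\,dt$. Let $\bar\Gamma(r)$ be the mean of $\Gamma$ over $\partial B'_r$. By \eqref{eq:radial},
\[
\Bigl(\int_1^R|\bar\Gamma'|\,dr\Bigr)^2\le\log R\int_1^Rr|\bar\Gamma'|^2dr\le C(1+\delta\log R)\log R .
\]
Therefore
\[
\limsup_{R\to\infty}\frac1{\log R}\fint_{B'_R}(f_2-f_1)\le C\sqrt\delta .
\]
For small $\delta$ this contradicts \eqref{eq:gap}, because $c$ and $C$ depend only on $n$.
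\end{proof}

\section{Proof of the Main Theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
For $n=1$ the equation is isotropic after a dilation, and (I) applies. Let $2\le n\le7$ and $u\not\equiv\pm1$, so that $|u|<1$. Condition \eqref{eq:stable} is invariant under linear changes of variables. Hence we may assume $(1-\delta_*)I\le D^2\Phi\le(1+\delta_*)I$.

For small $\delta_*$, Proposition \ref{prop:one} shows that, in the coordinates of Section \ref{sec:number}, $\Sigma$ is a single graph $f$ with
\[
|f(y)-f(y')|\le C\log(2+|y-y'|).
\]
We may assume that $u>0$ above it. Let $|u(x)|\le b<1$, and let $\xi$ be a unit vector with $\xi_n>0$. By \eqref{eq:decay2}, $\dist(x,\Sigma)\le C_b$. So $x+s\xi$ lies above $\Sigma$, and $x-s\xi$ lies below it, at vertical distance at least $s\xi_n-C\log(2+s)-C_b$. Using \eqref{eq:decay2} again, we obtain \eqref{eq:cone} with $p=e_n$. By Lemma \ref{lem:slide}, $u$ is a planar front.
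\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Lemma \ref{lem:profiles}, $u$ is a global minimizer. Let $E$ be a blow-down as in (M2). The density estimate (M1) gives $0\in\partial E$, and \eqref{eq:mono} gives $E-se_n\subset E$ for $s>0$. By Proposition \ref{prop:subgraph}, $E$ is a halfspace. Corollary \ref{cor:savin} shows that $u$ is a planar front.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:profiles}, the limits $u^\pm$ are stable solutions for $\bar F$ in dimension $n-1\le7$. By Theorem \ref{thm:stable}, each of them is $\pm1$ or a planar front. After decreasing $\delta_*$, condition \eqref{eq:B} holds by Lemma \ref{lem:B}. Theorem \ref{thm:B} now gives
\[
u(x)=\tanh\Bigl(\frac{p\cdot x+c}{\sqrt2}\Bigr)\qquad\text{with }F(p)=1,\ p_n>0.\qedhere
\]
\end{proof}

\end{document}
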